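\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title[Smale's sixth problem for any number of bodies]{Smale's sixth problem for any number of bodies,\\ with a dominant mass or an irrational exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two finiteness theorems for central configurations of $n$ bodies. Both hold for every $n$, and neither assumes that the masses are generic. First, for the Newtonian potential in the plane, if $n-1$ positive masses are prescribed arbitrarily and the last mass is large enough, then there are at most $(4n)^{2n}$ central configurations up to similarity. Second, for the potential $r^{-\alpha}$ with $\alpha$ irrational, the number of central configurations is finite for all positive masses and in every dimension. For given $n$ the same is true for all but finitely many rational $\alpha$. In the Newtonian planar problem, finiteness for all positive masses was known for at most six bodies, and finiteness for generic masses was known for all $n$. The first proof shows that the real solutions of the coorbital problem are isolated among its complex solutions, even when they are degenerate. The second compares the exponent with one of its Galois conjugates. The Newtonian problem for arbitrary positive masses and $n\ge7$ remains open.
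\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a real number $\alpha$ and masses $m_1,\dots,m_n>0$, with $n\ge3$. Distinct points $q_1,\dots,q_n$ of $\R^d$ form a \emph{central configuration with exponent $\alpha$} if, for some $\lambda\in\R$ and $c\in\R^d$,
\begin{equation}\label{eq:cc}
\lambda\,m_i(q_i-c)=\sum_{j\ne i}\frac{m_im_j\,(q_i-q_j)}{|q_i-q_j|^{\alpha+2}}\qquad(i=1,\dots,n).
\end{equation}
Newton's law of gravitation is the case $\alpha=1$. Similarities preserve the set of solutions. The sixth problem in Smale's list \cite{Sma98} is to decide whether, for $\alpha=1$ and $d=2$, the solutions always form finitely many similarity classes.

There are $n!/2$ collinear classes, by Moulton \cite{Mou10}. The problem was solved for four bodies by Hampton and Moeckel \cite{HM06}, and for five bodies, outside a set of masses of codimension two, by Albouy and Kaloshin \cite{AK12}. Tomar \cite{Tom26a} solved it for five arbitrary positive masses; see also \cite{CT26,LL26a}. He then solved it for six \cite{Tom26b}. Both of his proofs rely on computation. For general $n$, Xia \cite{Xia91} counted the solutions when the masses decrease rapidly. Liu and Liu \cite{LL26c} proved finiteness for every $n$ and generic masses. Their theorem allows two masses to be prescribed, or one linear relation to be imposed. Other generic results are listed in \cite[\S1.1]{Tom26b}. Our first theorem allows all masses but one to be prescribed.

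\begin{theorem}\label{thm:newton}
For every $n$ there are constants $C,k>0$ with the following property. If $0<m_1\le\dots\le m_n$ and
\[
\frac{m_n}{m_{n-1}}\ \ge\ C\Big(\frac{m_{n-1}}{m_1}\Big)^{k},
\]
then the Newtonian planar problem with these masses has at most $(4n)^{2n}$ central configurations up to orientation-preserving similarity.
\end{theorem}

No exceptional set is removed from this region. It contains the mass vectors $(1,\dots,1,m)$ with $m$ large, and the small masses may satisfy any number of algebraic relations. By Moulton's count, the logarithm of the bound has the correct order $n\log n$.

Our second theorem has no condition on the masses or on the dimension. The condition is on the exponent instead.

\begin{theorem}\label{thm:exponent}
For every $n$ there is a finite set $\cE_n\subset\Q$ with the following property. If $\alpha\in\R\setminus\cE_n$, in particular if $\alpha$ is irrational, then for every $m\in(\R_{>0})^n$ and every $d$ there are finitely many central configurations with exponent $\alpha$ in $\R^d$, up to similarity. Their number has a bound that depends only on $n$.
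\end{theorem}

For each $n$, finiteness for all positive masses therefore holds at all exponents $\alpha\ne1$ close enough to Newton's. Together with \cite{Tom26a,Tom26b}, this extends the planar theorems for five and six bodies from $\alpha=1$ to an open interval of exponents. The closest earlier results outside the plane concern configurations of dimension $n-2$. They treat generic masses \cite{Moe01}, also for homogeneous potentials \cite{Dia26}, or five Newtonian bodies with arbitrary positive masses \cite{LL26b}. The set $\cE_n$ cannot be omitted from the statement (Remark~\ref{rem:rational}).

We do not solve Smale's problem in full. That would require Theorem~\ref{thm:newton}, with some finite bound, for all positive masses. It would also follow if $1$ could be left out of every $\cE_n$. Neither of our theorems contains the Newtonian theorems of \cite{Tom26a,Tom26b}.

\subsection*{The method}
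The proofs have three parts.

\emph{The ring.} When one mass dominates, the other bodies gather near a circle around it. Their limiting angles solve the equations of the coorbital problem \cite{CLN94}. These equations have degenerate solutions for some masses \cite{CCLM15}, so the implicit function theorem is not enough. We show that every real solution is nevertheless isolated among the complex ones. As in \cite{AK12,Tom26a}, we study a hypothetical curve of solutions at its places. We do not classify the places. We exhibit functions that have no pole at any of them, a strategy used in \cite{LL26b} and, for equilibria of point charges, in \cite{EP26}.

\emph{Clusters.} Several small bodies may tend to one point of the circle. After rescaling they form a nondegenerate radial chain. Such clusters were studied by Moeckel \cite{Moe97}; we prove the estimates that we need. The rescaled equations are holomorphic in the masses and in a cube root of the mass ratio, and an isolated complex zero splits into at most as many zeros as its multiplicity. This gives Theorem~\ref{thm:newton}.

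\emph{Conjugate exponents.} Along an arc of central configurations, the squared distances and their powers generate a function field. The equations give a linear relation between logarithmic differentials of this field, and the relation stays true when $\alpha$ is replaced in it by any other number. At $\alpha$ itself, a lemma of Ax \cite{Ax71} shows that all such relations come from relations with constant coefficients. Ax's work was applied to irrational powers by Zilber \cite{Zil02}. A theorem of Deligne \cite{Del71} lets us carry the conclusion over to a conjugate $\beta\ne\alpha$. There it says that a sum of squares with positive weights vanishes. This gives Theorem~\ref{thm:exponent}.

\subsection*{Organization}
Section~\ref{sec:setup} normalizes the equations and lists the results that we quote. Section~\ref{sec:ring} treats the ring and \S\ref{sec:clusters} the clusters. Theorem~\ref{thm:newton} is proved in \S\ref{sec:proof1}. Sections~\ref{sec:energy} and~\ref{sec:proof2} prove Theorem~\ref{thm:exponent} and are independent of \S\S\ref{sec:ring}--\ref{sec:proof1}.

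\section{Normalized central configurations}\label{sec:setup}

\subsection{The normalized system}
Put $M=\sum_im_i$ and $r_{ij}=|q_i-q_j|$. A configuration is a \emph{normalized central configuration} if
\begin{equation}\label{eq:norm}
\sum_{j\ne i}m_j\big(1-r_{ij}^{-\alpha-2}\big)(q_i-q_j)=0\qquad(i=1,\dots,n).
\end{equation}
This system is invariant under isometries and under multiplication of all masses by a common factor.

\begin{lemma}\label{lem:norm}
Let $\alpha\ne-2$. For every central configuration $q$ there is exactly one $t>0$ such that $tq$ is normalized.
\end{lemma}

\begin{proof}
The scalar products of \eqref{eq:cc} with $q_i-c$ add up to $\lambda\sum_im_i|q_i-c|^2=\sum_{i<j}m_im_jr_{ij}^{-\alpha}$. Hence $\lambda>0$. The sum of the equations \eqref{eq:cc} then shows that $c$ is the centre of mass, so that $M(q_i-c)=\sum_jm_j(q_i-q_j)$. Thus \eqref{eq:norm} is \eqref{eq:cc} with $\lambda=M$. The dilation by $t$ multiplies $\lambda$ by $t^{-\alpha-2}$.
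\end{proof}

\subsection{Inputs from the literature}\label{ss:inputs}
We use the following results. The first three serve for Theorem~\ref{thm:newton} and the last two for Theorem~\ref{thm:exponent}. The \emph{multiplicity} of an isolated zero of a holomorphic map germ $\C^l\to\C^l$ is the dimension of its local algebra.
\begin{enumerate}[label=\textup{(I\arabic*)}]
\item Let $G(\cdot\,;\pi)$ be such a map, depending holomorphically on a parameter $\pi$, and let $\xi^*$ be an isolated zero of $G(\cdot\,;\pi^*)$ of multiplicity $e$. Then $\xi^*$ has a neighbourhood that contains at most $e$ zeros of $G(\cdot\,;\pi)$ for every $\pi$ near $\pi^*$ \cite[\S5]{AGV85}.
\item The multiplicities of the isolated common zeros of $l$ polynomials on $\C^l$ add up to at most the product of their degrees \cite[\S12.3]{Ful98}.
\item First-order formulas over the ordered field $\R$ define semialgebraic sets, and a semialgebraic function of one variable grows at most polynomially at infinity \cite[\S\S2.2 and 2.6]{BCR98}.
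\item The real field with the exponential and the restricted analytic functions is o-minimal, and each of its definable sets is a finite union of connected real-analytic submanifolds \cite{DM94}. In particular a definable subset of $\R$ that contains no interval is finite. The finite members of a definable family have bounded cardinality \cite[Ch.~3]{Dri98}.
\item Let $X$ be a smooth complex algebraic variety, and let $\omega$ be a $\C$-linear combination of forms $\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_l}{f_l}$, where the $f_i$ are invertible regular functions on $X$. If the class of $\omega$ in $H^l(X,\C)$ is zero, then $\omega=0$. This is the injectivity of global logarithmic forms into cohomology \cite[3.2.13 and 3.2.14]{Del71}.
\end{enumerate}

\section{The ring system and its places}\label{sec:ring}

Let $\ell\ge2$ and $\nu_1,\dots,\nu_\ell>0$. For angles $\vartheta_1=0,\vartheta_2,\dots,\vartheta_\ell$ and $a<b$ put $d_{ab}=d_{ba}=2\sin\frac{\vartheta_b-\vartheta_a}2$. The \emph{ring system} is
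\begin{equation}\label{eq:ring}
\Phi_a(\vartheta):=\sum_{b\ne a}\nu_b\big(1-d_{ab}^{-3}\big)\sin(\vartheta_a-\vartheta_b)=0\qquad(a=2,\dots,\ell).
\end{equation}
Since $\sum_{a=1}^\ell\nu_a\Phi_a=0$, it implies $\Phi_1=0$. We allow complex angles with all $d_{ab}\neq0$. A solution is \emph{ordered} if it is real and $0=\vartheta_1<\vartheta_2<\dots<\vartheta_\ell<2\pi$. The $d_{ab}$ are then the mutual distances of the points $e^{\ii\vartheta_a}$.

\subsection{The algebraic form}
Put $v_a=e^{\ii\vartheta_a/2}$ and $z_a=v_a^2$, so that $v_1=1$ and $d_{ab}=-\ii(v_b/v_a-v_a/v_b)$ for $a<b$. Let
\[
A=\sum_{b=1}^\ell\nu_bz_b,\qquad B=\sum_{b=1}^\ell\frac{\nu_b}{z_b},\qquad h_{ab}=\frac{z_a/z_b-z_b/z_a}{d_{ab}^3}=-h_{ba}.
\]
The equation $2\ii\,\Phi_a=0$ reads
\begin{equation}\label{eq:ringalg}
Bz_a-\frac A{z_a}=\sum_{b\ne a}\nu_bh_{ab}.
\end{equation}
Inserting the formula for $d_{ab}$ gives, with $\zeta=z_a/z_b$,
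\begin{equation}\label{eq:h}
h_{ab}=\pm\ii\,\frac{v_av_b(z_a+z_b)}{(z_a-z_b)^2},\qquad h_{ab}^2=-\frac{\zeta(\zeta+1)^2}{(\zeta-1)^4}.
\end{equation}
On the Riemann sphere the last function has a pole only at $\zeta=1$.

\subsection{Functions without poles}

\begin{lemma}\label{lem:places}
Let $\Gamma$ be an irreducible algebraic curve of solutions of \eqref{eq:ringalg} in the set where $v_1=1$ and the $z_a$ are nonzero and distinct. Then $A$ and $B$ vanish identically on $\Gamma$.
\end{lemma}

\begin{proof}
Let $P$ be a place of $\Gamma$, that is, a point of its smooth projective model. Call $a$ and $b$ equivalent if $z_a/z_b$ takes the value $1$ at $P$. By \eqref{eq:h}, $h_{ab}$ is regular at $P$ when $a$ and $b$ are not equivalent.

Fix an index $a$, with equivalence class $S$. We add the equations \eqref{eq:ringalg} of the indices $b\in S$ with the weights $\nu_b$. The terms $h_{bb'}$ with $b,b'\in S$ cancel by antisymmetry. Hence
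\[
Bz_a\sum_{b\in S}\nu_b\frac{z_b}{z_a}\ -\ \frac A{z_a}\sum_{b\in S}\nu_b\frac{z_a}{z_b}
\]
is regular at $P$. Both sums take the value $\sum_{b\in S}\nu_b>0$ at $P$. We obtain the following rule.
\begin{itemize}
\item[$(*)$] If one of $Bz_a$ and $A/z_a$ has a pole at $P$, then both have, and their quotient $Bz_a^2/A$ takes the value $1$ at $P$.
\end{itemize}

Suppose that such a pole occurs for some $a$. By $(*)$ the product $AB$ has a pole at $P$. Since $AB=(Bz_b)(A/z_b)$, the hypothesis of $(*)$ then holds for every index $b$. So $Bz_b^2/A$ takes the value $1$ for every $b$, and all quotients $z_b/z_{b'}$ take values $\pm1$ at $P$. But then $AB=\sum_{b,b'}\nu_b\nu_{b'}z_b/z_{b'}$ is regular at $P$, a contradiction.

Thus the functions $Bz_a$ and $A/z_a$ have no poles and are constant on $\Gamma$. If $B\not\equiv0$, then $z_a=(Bz_a)/(Bz_1)$ is constant for every $a$, which is impossible on a curve. The same argument applies if $A\not\equiv0$.
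\end{proof}

\begin{proposition}\label{prop:ring}
Every ordered solution of \eqref{eq:ring} is isolated among the complex solutions. The multiplicities of the ordered solutions add up to at most $(6\ell)^{\ell-1}$.
\end{proposition}

\begin{proof}
The $v_a$, $a\ge2$, are local holomorphic coordinates. If an ordered solution $\vartheta^*$ were not isolated, it would lie on a curve $\Gamma$ as in Lemma~\ref{lem:places}. By that lemma the right sides of \eqref{eq:ringalg} vanish on $\Gamma$. This says that $\Gamma$ consists of critical points of
\[
W(\vartheta)=\sum_{a<b}\nu_a\nu_b\,\psi(\vartheta_b-\vartheta_a),\qquad \psi(x)=\frac1{2\sin(x/2)}.
\]
On $(0,2\pi)$ we have $\psi''(x)=\big(1+\cos^2\frac x2\big)\big/\big(8\sin^3\frac x2\big)>0$. So the Hessian of $W$ at $\vartheta^*$, which is the form $\sum_{a<b}\nu_a\nu_b\psi''(\vartheta_b^*-\vartheta_a^*)(\xi_b-\xi_a)^2$ on $\{\xi_1=0\}$, is positive definite. By the inverse function theorem $\vartheta^*$ is isolated among the complex critical points of $W$. This contradicts $\vartheta^*\in\Gamma$.

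For the count we multiply \eqref{eq:ringalg} by $\prod_bz_b\prod_{b\ne a}(z_a-z_b)^2$, which does not vanish at an ordered solution. By \eqref{eq:h} the result is a polynomial equation of degree at most $2\ell+4(\ell-1)$ in $v_2,\dots,v_\ell$. Distinct ordered solutions have distinct $v$. Now (I2) applies.
\end{proof}

For $\ell=1$ the ring system is empty. We give it one ordered solution, of multiplicity one, so that Proposition~\ref{prop:ring} remains true.

\section{Clusters of small masses}\label{sec:clusters}

In this section and the next, $\alpha=1$ and the plane is identified with $\C$. Put $N=n-1$, and take the masses $m_n=1$ and $m_i=\eps\mu_i$ for $i\le N$. By Lemma~\ref{lem:norm}, each class of central configurations under orientation-preserving similarities has exactly one normalized member with $q_n=0$ and $q_1>0$. With $g(q)=(1-|q|^{-3})q$, this member solves
\begin{equation}\label{eq:light}
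g(q_i)+\eps\sum_{j\ne i}\mu_j\,g(q_i-q_j)=0\quad(i=1,\dots,N),\qquad q_1>0 .
\end{equation}
Here and below the indices $i,j$ run from $1$ to $N$, and the $q_i$ are distinct and nonzero. Write $q_i=\rho_ie^{\ii\theta_i}$ and $\theta_{ij}=\theta_i-\theta_j$. The radial and angular components of \eqref{eq:light} give $E_i=T_i=0$, where
\begin{align*}
E_i&=\rho_i-\rho_i^{-2}+\eps\sum_{j\ne i}\mu_j\big(1-r_{ij}^{-3}\big)(\rho_i-\rho_j\cos\theta_{ij}),\\
T_i&=\sum_{j\ne i}\mu_j\big(1-r_{ij}^{-3}\big)\rho_i\rho_j\sin\theta_{ij}.
\end{align*}
We put $\eta=\eps^{1/3}$.

\subsection{Orders along a sequence}

\begin{lemma}\label{lem:orders}
Consider a sequence of solutions of \eqref{eq:light} with $\eps\to0$ and $\mu\to\mu^*\in(\R_{>0})^N$. Along a subsequence there is a partition $S_1,\dots,S_\ell$ of $\{1,\dots,N\}$, with $1\in S_1$, such that
\begin{equation}\label{eq:coords}
\rho_i=1+\eta x_i,\qquad \theta_i=\vartheta_a+\eta y_i\qquad(i\in S_a),
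\end{equation}
where $\vartheta_1=0$, $y_i=0$ for $i=i_a:=\min S_a$, and
\begin{enumerate}[label=\textup{(\alph*)}]
\item $(x,y,\vartheta)$ converges to a real point $(x^*,0,\vartheta^*)$;
\item $0=\vartheta_1^*<\dots<\vartheta_\ell^*<2\pi$;
\item $x_i^*\ne x_j^*$ whenever $i\ne j$ lie in the same set $S_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
We pass to subsequences whenever needed. For a set $S$ of indices and a point $p$, the scalar products of \eqref{eq:light} with $\mu_i(q_i-p)$, $i\in S$, add up to
\begin{equation}\label{eq:virial}
\sum_{i\in S}\mu_i\,g(q_i)\cdot(q_i-p)
+\eps\sum_{\substack{i,j\in S\\ i<j}}\mu_i\mu_j\big(r_{ij}^2-r_{ij}^{-1}\big)
+\eps\sum_{\substack{i\in S\\ j\notin S}}\mu_i\mu_j\,g(q_i-q_j)\cdot(q_i-p)=0 .
\end{equation}

\emph{Step 1: the $q_i$ are bounded.} Suppose that $R=\max_i|q_i|\to\infty$. We may assume that all $q_i/R$ converge. Let $\xi$ be a limit of modulus one, and let $S=\{i:q_i/R\to\xi\}$. We add the equations \eqref{eq:light}, $i\in S$, with the weights $\mu_i/R$. The terms with $j\in S$ cancel. For $j\notin S$ we have $r_{ij}\to\infty$, hence $|g(q_i-q_j)|\le2R$. In the limit we get $\sum_{i\in S}\mu_i^*\xi=0$, which is false. So we may assume that all $q_i$ converge.

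\emph{Step 2: their limits are nonzero.} Otherwise we apply \eqref{eq:virial} to $S=\{i:q_i\to0\}$ and $p=0$. The first term is $\sum_{i\in S}\mu_i(\rho_i^2-\rho_i^{-1})$ and tends to $-\infty$. The second is eventually at most $0$, and the third tends to $0$. This is a contradiction.

\emph{Step 3: the quotients $r_{ij}/\eta$ are bounded away from $0$.} Let $\delta=\min_{i<j}r_{ij}$, and suppose that $\delta/\eta\to0$. We may assume that $\delta=r_{i_0j_0}$ for a fixed pair and that every $r_{ij}/\delta$ converges in $[1,\infty]$. Let $S$ be the set of $i$ for which $|q_i-q_{i_0}|/\delta$ is bounded, and let $p$ be the centre of mass of $S$. Then $q_i-p=O(\delta)$ for $i\in S$.

In the first term of \eqref{eq:virial} we may replace $g(q_i)$ by $g(q_i)-g(p)$. By Step~2, $g$ is Lipschitz near the limit of $p$, so this term is $O(\delta^2)$. The second term is at most $-c\eps/\delta$ for some $c>0$. In the third, $|g(q_i-q_j)|\le r_{ij}+r_{ij}^{-2}=o(\delta^{-2})$, so this term is $o(\eps/\delta)$. Hence $\eps/\delta=O(\delta^2)$, contrary to $\delta/\eta\to0$.

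\emph{Step 4: the radii.} By \eqref{eq:light} and Steps 1 and 3, $|g(q_i)|=O(\eps\eta^{-2})=O(\eta)$. Since $|g(q_i)|=|\rho_i-\rho_i^{-2}|\ge|\rho_i-1|$, the numbers $x_i=(\rho_i-1)/\eta$ are bounded. We may assume that they converge.

\emph{Step 5: the angles.} Let $e^{\ii\vartheta_a^*}$ be the distinct limits of the $q_i$, numbered as in (b), and let $S_a$ be the set of $i$ with $q_i\to e^{\ii\vartheta_a^*}$. We choose the arguments so that $\theta_1=0$ and $\theta_i\to\vartheta_a^*$ for $i\in S_a$, and put $\vartheta_a=\theta_{i_a}$. Fix $a$, and let $\Delta=\max_{i,j\in S_a}|\theta_{ij}|$, so that $\Delta\to0$. In the identity $\sum_{i\in S_a}\mu_i(\theta_i-\vartheta_a)T_i=0$, the terms with $j\notin S_a$ are $O(\Delta)$. Therefore
\[
\sum_{\substack{i,j\in S_a\\ i<j}}\mu_i\mu_j\big(r_{ij}^{-3}-1\big)\rho_i\rho_j\,\theta_{ij}\sin\theta_{ij}=O(\Delta).
\]
All terms on the left are eventually nonnegative, and $r_{ij}=O(\eta+\Delta)$ by Step~4. A pair with $|\theta_{ij}|=\Delta$ gives $\Delta^2(\eta+\Delta)^{-3}=O(\Delta)$. Hence $\Delta=O(\eta^3+\Delta^3)$, and so $\Delta=O(\eta^3)$. This proves $y\to0$. Finally $r_{ij}/\eta\to|x_i^*-x_j^*|$ for $i,j\in S_a$, and Step~3 gives (c).
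\end{proof}

The \emph{type} of such a subsequence is the list $S_1,\dots,S_\ell$ together with the order of the numbers $x_i^*$ on each $S_a$. A type is determined by a permutation of $1,\dots,N$ and a way of cutting it into blocks. So there are at most $2^{N-1}N!$ types.

\subsection{The weighted system}
Fix a type. We use \eqref{eq:coords}, with $\vartheta_1=0$ and $y_{i_a}=0$, to introduce the $2N-1$ unknowns $(x,y,\vartheta)$. Let $G(x,y,\vartheta;\eta,\mu)$ be the map with the $2N-1$ components
\[
\eta^{-1}E_i\quad(1\le i\le N),\qquad \eta^2T_i\quad(i\ne i_1,\dots,i_\ell),\qquad \sum_{i\in S_a}\mu_iT_i\quad(2\le a\le\ell).
\]
We write $x_{ij}=x_i-x_j$ and $y_{ij}=y_i-y_j$.

\begin{lemma}\label{lem:weighted}
Let $(x^*,0,\vartheta^*)$ be a real point that satisfies \textup{(b)} and \textup{(c)} of Lemma~\ref{lem:orders}. Then $G$ extends holomorphically to a neighbourhood of $(x^*,0,\vartheta^*;0,\mu^*)$. At $\eta=0$ its three kinds of components are
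\begin{equation}\label{eq:leading}
3x_i-\sum_{j\in S_a\setminus\{i\}}\frac{\mu_jx_{ij}}{(x_{ij}^2+y_{ij}^2)^{3/2}},\qquad
-\sum_{j\in S_a\setminus\{i\}}\frac{\mu_jy_{ij}}{(x_{ij}^2+y_{ij}^2)^{3/2}},\qquad
\nu_a\Phi_a(\vartheta),
\end{equation}
where $i\in S_a$ and $\Phi_a$ is formed with the weights $\nu_b=\sum_{j\in S_b}\mu_j$.
\end{lemma}

\begin{proof}
We have $r_{ij}^2=(\rho_i-\rho_j)^2+4\rho_i\rho_j\sin^2(\theta_{ij}/2)$. If $i\in S_a$ and $j\in S_b$ with $a\ne b$, then by (b) the function $r_{ij}$ is holomorphic and nonzero near the point, and it equals $d_{ab}$ at $\eta=0$. Such pairs contribute multiples of $\eta^2$ to the components of the first two kinds.

If $i,j\in S_a$, then $r_{ij}=\eta R_{ij}$ with
\[
R_{ij}^2=x_{ij}^2+4\rho_i\rho_j\,\eta^{-2}\sin^2(\eta y_{ij}/2).
\]
By (c), $R_{ij}$ is holomorphic and nonzero near the point. At $\eta=0$ its square is $x_{ij}^2+y_{ij}^2$. The pair contributes
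\[
\mu_j\big(\eta^3-R_{ij}^{-3}\big)\frac{\rho_i-\rho_j\cos(\eta y_{ij})}\eta
\qquad\text{and}\qquad
\mu_j\big(\eta^3-R_{ij}^{-3}\big)\rho_i\rho_j\frac{\sin(\eta y_{ij})}\eta
\]
to $\eta^{-1}E_i$ and to $\eta^2T_i$. The two fractions are holomorphic, with the values $x_{ij}$ and $y_{ij}$ at $\eta=0$. Likewise $(\rho_i-\rho_i^{-2})/\eta$ is holomorphic, with the value $3x_i$. In $\sum_{i\in S_a}\mu_iT_i$ the pairs inside $S_a$ cancel identically, and the other pairs give $\nu_a\Phi_a$ at $\eta=0$.
\end{proof}

\subsection{Leading solutions}
A \emph{leading solution} of a given type is a real zero $(x^*,0,\vartheta^*)$ of \eqref{eq:leading}, with $\mu=\mu^*$, that satisfies (b) and (c) of Lemma~\ref{lem:orders} and in which the $x_i^*$ are ordered as the type prescribes.

\begin{proposition}\label{prop:leading}
Every leading solution is an isolated complex zero of $G(\cdot\,;0,\mu^*)$. The multiplicities of the leading solutions of one type add up to at most $(6N)^{N-1}$.
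\end{proposition}

\begin{proof}
The first two kinds of components in \eqref{eq:leading} involve only $(x,y)$, and the third involves only $\vartheta$. At $y=0$ the first kind vanishes exactly at the critical points of
\[
\frac32\sum_i\mu_i^*x_i^2+\sum_a\sum_{\substack{i,j\in S_a\\ i<j}}\frac{\mu_i^*\mu_j^*}{|x_{ij}|}.
\]
This function is strictly convex on the convex set defined by the orders of the type. So the type determines $x^*$.

Define $(L\xi)_i=\sum_{j\in S_a\setminus\{i\}}\mu_j^*|x_{ij}^*|^{-3}(\xi_i-\xi_j)$ for $i\in S_a$. Then
\begin{equation}\label{eq:laplace}
\sum_i\mu_i^*\xi_i(L\xi)_i=\sum_a\sum_{\substack{i,j\in S_a\\ i<j}}\mu_i^*\mu_j^*\frac{(\xi_i-\xi_j)^2}{|x_{ij}^*|^3}.
\end{equation}
At $(x^*,0)$ the Jacobian of the first two kinds of components is real and block diagonal. Its $x$-block is $3+2L$, which is invertible by \eqref{eq:laplace}. Its $y$-block is $-L$ with the rows and columns $i_1,\dots,i_\ell$ deleted. A real vector in the kernel of this block, extended by $\xi_{i_a}=0$, makes the left side of \eqref{eq:laplace} vanish. It is then constant on each $S_a$, hence zero.

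So $(x^*,0)$ is a simple zero of the first two kinds of components. Since $\vartheta^*$ is an ordered solution of the ring system, Proposition~\ref{prop:ring} shows that the leading solution is isolated. Its multiplicity is that of $\vartheta^*$, and the bound follows from $\ell\le N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:newton}}\label{sec:proof1}

Put $Q=(4n)^{2n}$. For $\kappa\ge1$, call $\eps>0$ \emph{bad} if \eqref{eq:light} has more than $Q$ solutions for some $\mu\in[\kappa^{-1},1]^N$. Let $\Lambda(\kappa)$ be the supremum of $1$ and of the numbers $1/\eps$ with $\eps$ bad.

Suppose that $\Lambda(\kappa)=\infty$. Then there is a sequence $(\eps,\mu)\to(0,\mu^*)$, with $\mu^*\in[\kappa^{-1},1]^N$, and there are $Q+1$ distinct solutions for each of its terms. We apply Lemma~\ref{lem:orders} to the $Q+1$ sequences of solutions in turn. Along a common subsequence each of them has a type and, by Lemma~\ref{lem:weighted}, converges to a leading solution of that type. Sequences with the same type and the same limit give distinct zeros of one map $G(\cdot\,;\eta,\mu)$. By (I1) their number is at most the multiplicity of the limit. Proposition~\ref{prop:leading} gives
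\[
Q+1\le2^{N-1}N!\,(6N)^{N-1}\le12^NN^{2N}\le Q,
\]
a contradiction.

Thus $\Lambda$ is finite. It is nondecreasing, and it is semialgebraic by (I3). So there are $C,k>0$ with $\Lambda(\kappa)<C\kappa^k$ for all $\kappa\ge1$. For masses as in the theorem take $\eps=m_{n-1}/m_n$, $\mu_i=m_i/m_{n-1}$ and $\kappa=m_{n-1}/m_1$. Then $1/\eps>\Lambda(\kappa)$, and \eqref{eq:light} has at most $Q$ solutions. \qed

\section{The energy identities along an arc}\label{sec:energy}

In this section $\alpha\ne-2$, and $t\mapsto q(t)$ is a real-analytic arc of normalized central configurations in $\R^d$, with fixed positive masses, defined near $t=0$. For a pair $e=\{i,j\}$ put
\[
w_e=m_im_j,\qquad s_e=r_{ij}^2,\qquad p_e=r_{ij}^{-\alpha}.
\]
A dot denotes $d/dt$. Then
\begin{equation}\label{eq:power}
2\,\dot p_e/p_e+\alpha\,\dot s_e/s_e=0 .
\end{equation}

Let $F$ be the field of germs of meromorphic functions of $t$ at $0$. Let $K\subset F$ be the subfield generated over $\C$ by the coordinates of the $q_i$ and by the $p_e$. We write $\Omega_K$ for its space of K\"ahler differentials over $\C$. The dimension of $\Omega_K$ over $K$ is the transcendence degree of $K$, which may exceed one. The differential $df\in\Omega_K$ must therefore be distinguished from $\dot f\,dt$. There is a $K$-linear map $\Omega_K\to F$ with $df\mapsto\dot f$, which we call \emph{evaluation on the arc}. For $\gamma\in\C$ put
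\[
\omega_e(\gamma)=2\,\frac{dp_e}{p_e}+\gamma\,\frac{ds_e}{s_e}\in\Omega_K .
\]

\subsection{A relation for all exponents}

\begin{lemma}\label{lem:relation}
For every $\gamma\in\C$ we have $\sum_ew_ep_e\,\omega_e(\gamma)=0$.
\end{lemma}

\begin{proof}
Put $J=\sum_ew_es_e$ and $U=\sum_ew_ep_e$. The equations \eqref{eq:norm} are the identities
\[
\sum_{j\ne i}w_{ij}\big(1-p_{ij}/s_{ij}\big)(q_i-q_j)=0
\]
in $K^d$. We take their scalar products with $q_i$, and then with $2\,dq_i$, and sum over $i$. Since $ds_{ij}=2(q_i-q_j)\cdot(dq_i-dq_j)$, we obtain
\begin{equation}\label{eq:two}
J=U,\qquad dJ=\sum_ew_ep_e\frac{ds_e}{s_e}.
\end{equation}
Evaluating the second identity on the arc and using \eqref{eq:power} gives $\dot U=-\frac\alpha2\dot J$. As $U=J$ and $\alpha\ne-2$, it follows that $U=J\in\C$. Hence $dU=dJ=0$ in $\Omega_K$. The equation $dU=0$ says $\sum_ew_ep_e\,dp_e/p_e=0$. By \eqref{eq:two}, the equation $dJ=0$ says $\sum_ew_ep_e\,ds_e/s_e=0$.
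\end{proof}

\subsection{Two ranks}
Let $\rank_K(\gamma)$ and $\rank_\C(\gamma)$ be the dimensions of the spans of the forms $\omega_e(\gamma)$ over $K$ and over $\C$. Clearly $\rank_K(\gamma)\le\rank_\C(\gamma)$. The argument for the next lemma is due to Ax \cite{Ax71}.

\begin{lemma}\label{lem:ax}
$\rank_K(\alpha)=\rank_\C(\alpha)$.
\end{lemma}

\begin{proof}
In characteristic zero the differentials of a transcendence basis form a basis of the K\"ahler differentials. So $\Omega_K$ embeds in $\Omega_F$. The Lie derivative along $d/dt$ is the additive map $\cL\colon\Omega_F\to\Omega_F$ with $\cL(f\,dh)=\dot f\,dh+f\,d\dot h$. It satisfies
\[
\cL(f\omega)=\dot f\omega+f\cL\omega,\qquad \cL(dh/h)=d(\dot h/h).
\]
By \eqref{eq:power}, $\cL\omega_e(\alpha)=0$ for all $e$.

Suppose that some of the $\omega_e(\alpha)$ are independent over $\C$ and dependent over $K$. Among their nontrivial relations $\sum_ef_e\omega_e(\alpha)=0$ over $F$, choose one with the fewest nonzero coefficients, and scale it so that one coefficient is $1$. Applying $\cL$ gives the shorter relation $\sum_e\dot f_e\omega_e(\alpha)=0$. Hence all $\dot f_e$ vanish and all $f_e$ lie in $\C$, a contradiction.
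\end{proof}

We call $\alpha,\beta\in\C$ \emph{conjugate} if they are roots of the same polynomials with rational coefficients.

\begin{lemma}\label{lem:conjugate}
If $\beta$ is conjugate to $\alpha$, then $\rank_K(\beta)=\rank_K(\alpha)$ and $\rank_\C(\beta)=\rank_\C(\alpha)$.
\end{lemma}

\begin{proof}
Since $K$ is finitely generated, it is the function field of a smooth affine variety $X$ on which all $s_e$ and $p_e$ are regular and invertible. For such a function $f$ the class of $df/f$ lies in $2\pi\ii\,H^1(X,\Q)$.

Let $I$ be a set of $l$ pairs, and put $\omega_I(\gamma)=\bigwedge_{e\in I}\omega_e(\gamma)$. The class of $(2\pi\ii)^{-l}\omega_I(\gamma)$ is a polynomial in $\gamma$ with coefficients in $H^l(X,\Q)$. Its coordinates in a rational basis lie in $\Q[\gamma]$, so it vanishes at $\alpha$ if and only if it vanishes at $\beta$. By (I5), $\omega_I(\alpha)=0$ if and only if $\omega_I(\beta)=0$. As $\rank_K(\gamma)$ is the largest size of a set $I$ with $\omega_I(\gamma)\ne0$, this proves the first equality.

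By (I5) with $l=1$, the number $\rank_\C(\gamma)$ is the rank of the classes of the forms $(2\pi\ii)^{-1}\omega_e(\gamma)$ in $H^1(X,\C)$. This is the rank of a matrix with entries in $\Q[\gamma]$. The same minors of this matrix vanish at $\alpha$ and at $\beta$.
\end{proof}

\subsection{Rigidity of the arc}

\begin{proposition}\label{prop:rigid}
If $\alpha$ is irrational, all mutual distances are constant along the arc.
\end{proposition}

\begin{proof}
There is a conjugate $\beta\ne\alpha$. If $\alpha$ is algebraic we take another root of its minimal polynomial, and otherwise we take $\alpha+1$. By Lemmas~\ref{lem:ax} and~\ref{lem:conjugate}, $\rank_K(\beta)=\rank_\C(\beta)$.

Let $c^1,\dots,c^l$ be a basis of the space of complex vectors $c$ with $\sum_ec_e\omega_e(\beta)=0$. These vectors remain independent over $K$. By the equality of the ranks they span all relations between the $\omega_e(\beta)$ over $K$. Lemma~\ref{lem:relation}, with $\gamma=\beta$, therefore gives $f_1,\dots,f_l\in K$ such that
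\begin{equation}\label{eq:span}
w_ep_e=\sum_{j=1}^lf_j\,c^j_e\qquad\text{for every pair }e.
\end{equation}
By \eqref{eq:power}, the evaluation of $\omega_e(\beta)$ on the arc is $(\beta-\alpha)\dot s_e/s_e$. Since $\beta\ne\alpha$, we get $\sum_ec_e^j\,\dot s_e/s_e=0$ for each $j$. We differentiate \eqref{eq:span} in $t$, multiply by $\dot s_e/s_e$ and sum over $e$. With \eqref{eq:power} this gives
\[
-\frac\alpha2\sum_ew_ep_e\Big(\frac{\dot s_e}{s_e}\Big)^2
=\sum_ew_e\dot p_e\frac{\dot s_e}{s_e}
=\sum_{j=1}^l\dot f_j\sum_ec_e^j\frac{\dot s_e}{s_e}=0 .
\]
For real $t$ the numbers $w_ep_e$ are positive and the $\dot s_e/s_e$ are real. As $\alpha\ne0$, every $\dot s_e$ vanishes.
\end{proof}

\section{Proof of Theorem~\ref{thm:exponent}}\label{sec:proof2}

For $\alpha\ne-2$ and $m\in(\R_{>0})^n$, let $Z_{\alpha,m}$ be the set of normalized central configurations in $\R^{n-1}$, and let $D_{\alpha,m}$ be its image under $q\mapsto(r_{ij}^2)_{i<j}$. A configuration of $n$ points in any $\R^d$ is congruent to one in $\R^{n-1}$, and it is determined up to isometry by its mutual distances. By Lemma~\ref{lem:norm} it suffices to bound the cardinality of $D_{\alpha,m}$. Since $r^{-\alpha-2}=\exp(-(\alpha+2)\log r)$, the sets $Z_{\alpha,m}$ and $D_{\alpha,m}$ form definable families in the structure of (I4).

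Let $\alpha$ be irrational. By (I4), $Z_{\alpha,m}$ is a finite union of connected real-analytic submanifolds. Every tangent vector of such a submanifold is tangent to an analytic arc in it. By Proposition~\ref{prop:rigid} the distances are constant on each submanifold. So $D_{\alpha,m}$ is finite.

By (I4) there is a number $Q_n$ such that every finite set $D_{\alpha,m}$ has at most $Q_n$ elements. The set of $\alpha\ne-2$ for which some $D_{\alpha,m}$ has more than $Q_n$ elements is definable. We have just shown that it lies in $\Q$. So it contains no interval, and it is finite. Adding $-2$ to it gives $\cE_n$. \qed

\begin{remark}\label{rem:rational}
A rational exponent has no conjugate other than itself, and Proposition~\ref{prop:rigid} can fail for it. Let $\alpha=-4$, and place unit masses at points $q_j$ of the unit circle of $\C$ with $\sum_jq_j=\sum_jq_j^2=0$. Then $\sum_j|q_i-q_j|^2(q_i-q_j)=3nq_i$, so the configuration is central. Any two distinct equilateral triangles inscribed in the circle satisfy these conditions. Hence $-4\in\cE_6$. Continuous families for potentials that are even powers of the distance are the subject of \cite{Nur26}. We know of no positive exponent that must belong to some $\cE_n$.
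\end{remark}

\section*{Use of AI tools}
This paper, including its proofs, was written by an AI system. No computer calculation enters the proofs.

\end{document}
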